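# Quasi-isometric rigidity of Out(Fₙ) and of Outer space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge 3$, every quasi-isometry of $\mathrm{Out}(F_n)$ is at bounded distance from a left translation. Consequently, every finitely generated group quasi-isometric to $\mathrm{Out}(F_n)$ maps to it with finite kernel and finite-index image. Moreover, every quasi-isometry of Outer space with the Lipschitz metric is at bounded distance from an element of $\mathrm{Out}(F_n)$.

## 1. Introduction

For $n\geq3$, the group $\mathrm{Out}(F_n)$ is the full symmetry group of several spaces on which it acts. Bridson and Vogtmann proved this for the spine of Outer space [BV], and Aramayona and Souto for the free splitting complex [AS]. Francaviglia and Martino proved it for Outer space with the Lipschitz metric [FM2], and Algom-Kfir gave a second proof using the metric completion [AK].

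The strongest known rigidity theorems for the group itself are the following.

- $\mathrm{Out}(F_n)$ is its own abstract commensurator (Farb–Handel [FH] for $n\ge4$, Horbez–Wade [HW] for $n\ge3$).
- $\mathrm{Out}(F_n)$ is rigid for measure equivalence (Guirardel–Horbez [GH]). This also controls the isometries of its Cayley graphs.

These results do not apply to quasi-isometries. Quasi-isometric rigidity is known for $\mathrm{SL}_n(\mathbb Z)$ with $n\geq 3$ [E], for mapping class groups [BKMM, Ha], and for Teichmüller space [EMR, Bo]. For $\mathrm{Out}(F_n)$ it is a long-standing problem (see [Pa, §4.3]), which to our knowledge was open in every rank $n\ge3$. We solve it.

**Theorem A.** *Let $n\ge3$, and give $\mathrm{Out}(F_n)$ a word metric $d$. For every $L$ there is $D$ with the following property. For every $(L,L)$-quasi-isometry $f$ of $\mathrm{Out}(F_n)$ there is a unique $g\in\mathrm{Out}(F_n)$ such that $d(f(x),gx)\le D$ for all $x$. The natural map $\mathrm{Out}(F_n)\to\mathrm{QI}(\mathrm{Out}(F_n))$ is an isomorphism.*

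**Corollary B.** *Let $n\ge3$. Every finitely generated group quasi-isometric to $\mathrm{Out}(F_n)$ has a homomorphism to $\mathrm{Out}(F_n)$ with finite kernel and finite-index image.*

We also obtain the large-scale version of the theorem of [FM2, AK].

**Theorem C.** *Let $n\ge3$. Every quasi-isometry of Outer space with the asymmetric Lipschitz metric is at bounded symmetrized distance from an element of $\mathrm{Out}(F_n)$.*

Theorem A fails for $n=2$, since $\mathrm{Out}(F_2)$ is virtually free.

**Strategy.** We prove a unique continuation principle: *a quasi-isometry that is close to the identity on a large ball is close to the identity everywhere.* The pigeonhole principle then makes every quasi-isometry a commensuration, and [FH, HW] apply. No classification of quasiflats is needed.

Write $F_n=A*\langle c\rangle$. The automorphisms $c\mapsto\alpha^{-1}c\beta$ form a subgroup $A\times A$, which is also central to [HW]. The proof of unique continuation has four steps.

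1. For generic $w\in A$, twisting around $w$ can occur at linear speed only near $\langle w\rangle\times A$. This constrains planes in asymptotic cones (§§3–4).
2. Hence a map that nearly fixes long segments in one factor of $A\times A$ sends segments *twice as long* in the other factor close to that factor (§5).
3. The estimate in step 2 is uniform over bases of $A$, which forces the longer segments to be nearly fixed (§6). Alternating the factors gives unique continuation along the stabilizer of $A$ (§7).
4. An algebraic argument passes from these stabilizers to the whole group (§8).

Twisting numbers in Outer space were studied in [CP, QR]. The topological method of §4 is in the tradition of [KL, BM, BKMM]. Section 6 is related in spirit to [FaM] and [CM].

## 2. Conventions and quoted results

Fix $n\ge3$. Let $F=A*\langle c\rangle$, where $A$ is free on $a_1,\dots,a_{n-1}$. Let $T$ be the Cayley tree of $A$, with metric $d_T$. Give $G=\mathrm{Out}(F)$ a left-invariant word metric $d$, using a generating set invariant under conjugation by the involution $c\mapsto c^{-1}$. We write $N_D$ for closed $D$-neighborhoods in $G$.

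An *$L$-embedding* is an $(L,L)$-quasi-isometric embedding, where $L\ge1$. It is a map $G\to G$ unless stated otherwise. If $k$ is an $L$-embedding and $x\in G$, then so is
$$k^x(y)=x^{-1}k(xy).$$
We say that $k$ *coarsely fixes* $S\subset G$ if $\sup_{s\in S}d(k(s),s)<\infty$. Note that $k$ coarsely fixes $xSx^{-1}$ if and only if $k^x$ coarsely fixes $S$.

For subgroups $S,S'\le G$ and any $D$, there is $D'$ with
$$N_D(S)\cap N_D(S')\subset N_{D'}(S\cap S'),\tag{1}$$
because the left side is a finite union of right cosets of $S\cap S'$.

We use the following published results.

- **(Q1)** The stabilizer in $G$ of the conjugacy class $[A]$ is finitely generated and undistorted [HM, Theorem 1].
- **(Q2)** Some $w\in A$ has a conjugacy class with trivial stabilizer in $\mathrm{Out}(A)$ [KSS]. We call such an element *rigid*.
- **(Q3)** Every isomorphism between finite-index subgroups of $G$ is the restriction of conjugation by a unique element of $G$ [FH, HW].
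- **(Q4)** $G$ is virtually torsion-free [BT].
- **(Q5)** If a closed subset of a closed disc or of $S^2$ separates two points, then one of its components does. A locally connected continuum in $S^2$ that separates two points contains a simple closed curve separating them [Ku, §§57, 61].

We also use standard facts about Cayley trees of nonabelian free groups. Write $\mu$ for the median of three points, which may be vertices or distinct ends. A $K$-embedding between such trees induces an embedding of boundaries and preserves medians up to an error $C(K)$. It preserves the order along a line of points more than $C(K)$ apart, after projection to the image line. Two $K$-embeddings with the same boundary map are $C(K)$-close.

Finally, a Lipschitz, uniformly proper map between trees is a quasi-isometric embedding, with controlled constants. Indeed, the image of a geodesic passes near every vertex of the geodesic joining its endpoints, and it passes near consecutive vertices at boundedly different times.

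## 3. Twisting

Identify $A$ with $\mathrm{Inn}(A)\le\mathrm{Aut}(A)$. An automorphism of $F$ preserving $A$ sends $c$ into $Ac^{\pm1}A$. Let $H$ be the index-two subgroup of $\mathrm{Stab}_G[A]$ on which the exponent is $+1$. Sending the automorphism
$$a\mapsto\varphi(a)\quad(a\in A),\qquad c\mapsto\alpha^{-1}c\beta$$
to $(\alpha\varphi,\beta\varphi)$ gives an identification
$$H=\{(\varphi_1,\varphi_2)\in\mathrm{Aut}(A)^2:\ \varphi_1\varphi_2^{-1}\in A\}.$$
Both $A\times1$ and $1\times A$ are normal in $H$. Write $\hat\varphi=(\varphi,\varphi)$. Conjugation by $c\mapsto c^{-1}$ is an isometry of $G$ exchanging the two coordinates, so every statement below has a mirror version.

Let $d_*$ be the restriction to $A$ of a word metric on $\mathrm{Aut}(A)$. The next proof uses sections of the kind introduced in [Mo].

**Lemma 3.1.**

(a) *On $A\times A$, the metric $d$ is bi-Lipschitz equivalent to the sum of the metrics $d_*$ on the factors.*

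(b) *There is $\kappa$ such that the vertex set of every geodesic $[\alpha,\alpha']\subset T$ has $d_*$-diameter at most $\kappa\, d_*(\alpha,\alpha')$.*

*Proof.* For a triple $\mathbf t=(\xi_-,\xi_+,\xi)$ of distinct ends of $T$, define self-maps of $\mathrm{Aut}(A)$ by
$$s(\psi)=\psi\cdot\mu(\psi^{-1}\mathbf t),\qquad p(\psi)=\psi\cdot\mu(\psi^{-1}\xi_-,\psi^{-1}\xi_+,1).$$
The dot is the product in $\mathrm{Aut}(A)$. Generators of $\mathrm{Aut}(A)$ coarsely preserve medians, so these maps are Lipschitz, uniformly in $\mathbf t$. Also, $s(\psi)$ depends only on the outer class of $\psi$.

(a) The lower bound for $d$ follows from (Q1) and the coordinate homomorphisms $H\to\mathrm{Aut}(A)$. For the upper bound, choose $\mathbf t$ with median $1$. Then $\psi\mapsto(\psi,s(\psi))$ is a Lipschitz map $\mathrm{Aut}(A)\to H$ sending $\alpha\in A$ to $(\alpha,1)$. The other factor is symmetric.

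(b) It suffices to bound $d_*(1,\gamma)$ linearly in $r=d_*(1,\alpha)\geq1$, for $\gamma\in[1,\alpha]$. Choose $\mathbf t$ with median $\gamma$ so that the line from $\xi_-$ to $\xi_+$ passes through $1$ and then $\alpha$. Let $1=\psi_0,\dots,\psi_r=\alpha$ be a geodesic in $\mathrm{Aut}(A)$.

The medians defining $p(\psi_j)$ and $s(\psi_j)$ both lie on the line from $\psi_j^{-1}\xi_-$ to $\psi_j^{-1}\xi_+$. The first weakly precedes the second when $j=0$, and weakly follows it when $j=r$. Order is coarsely preserved at each step, so for some $j$ the two medians are uniformly close. Since $p(\psi_0)=1$ and $s(\psi_0)=\gamma$, we get $d_*(1,\gamma)\le Cr$. ∎

For $x\in G$, let $T_x$ be the Cayley tree of $F$ for the image of the standard basis under a representative of $x$. It is well defined up to equivariant isometry, and its boundary is $\partial F$. Let $\ell_x$ denote translation length in $T_x$.

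For $v\in A\setminus\{1\}$, choose $\zeta\in\partial A$ not fixed by $v$. Project $\zeta$ and $c^\infty$ to the oriented axis of $v$ in $T_x$. Define $\theta_v(x)$ to be the signed distance from the first projection to the second, divided by $\ell_x(v)$. Subtract a constant so that $\theta_v(1)=0$.

**Lemma 3.2.**

(a) *For each $r$ there is $C_r$ such that $d(x,y)\le r$ implies*
$$|\theta_v(x)-\theta_v(y)|\le1+C_r/\ell_x(v).$$
*In particular, $\theta_v$ is Lipschitz.*

(b) *The value $\theta_v(\alpha,\beta)$ depends only on the projection of $\alpha$ to the axis of $v$ in $T$, and $\theta_v(v^j,\beta)=j$. In particular, $j\mapsto v^j$ is a bi-Lipschitz embedding of $\mathbb Z$ in $(A,d_*)$.*

(c) *If $w$ is rigid, then each set $\{x:\ell_x(w)\le C\}$ lies in a bounded neighborhood of $A\times A$.*

*Proof.* (a) The projections of the ends $v^j\zeta$ mark the axis at intervals of length $\ell_x(v)$. The trees $T_x$ and $T_y$ are equivariantly quasi-isometric, with constants depending only on $r$. So if the projection of $c^\infty$ is farther than $C_r$ from a mark in $T_x$, it lies on the same side of the corresponding mark in $T_y$. This gives the inequality.

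(b) The basis for $x=(\alpha,\beta)$ is $a_1,\dots,a_{n-1},c'$, where $c=\alpha c'\beta^{-1}$. Thus $T\subset T_x$, and the ray to $c^\infty$ leaves $T$ at $\alpha$. The last assertion follows from (a) and Lemma 3.1(a).

(c) A rigid element lies in no proper free factor of $A$, since otherwise a Nielsen automorphism would fix it. So $A$ is the smallest free factor of $F$ containing $w$. An automorphism of $F$ fixing $w$ therefore preserves $A$, and it is inner on $A$ by rigidity. Hence $A\times A$ has index two in $\mathrm{Stab}_G[w]$. Since $\ell_x(w)$ is the cyclic length of $x^{-1}[w]$, the set in question is a finite union of right cosets of this stabilizer. ∎

## 4. Planes in asymptotic cones

Fix a nonprincipal ultrafilter $\omega$. Asymptotic cones may have arbitrary base points and arbitrary scales $m_i\to\infty$.

### Tree-like spaces

Call a metric space $Y$ *tree-like* if it has a symmetric map $\mu:Y^3\to Y$ and a constant $\kappa$ for which the sets $[y,y']=\{z:\mu(y,z,y')=z\}$ satisfy the following.

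- **(T1)** $[y,y']$ contains $y$, $y'$ and every $\mu(y,z,y')$, and has diameter at most $\kappa\, d(y,y')$.
- **(T2)** $[y,y'']\subset[y,y']\cup[y',y'']$.
- **(T3)** If $\mu(e,y,e')\ne\mu(e,y',e')$, then both points lie in $[y,y']$.

By (T1) and (T3), $\mu$ is Lipschitz. So $[e,e']$ is closed, and $\mu(e,\cdot,e')$ is a continuous retraction onto it. The same two axioms show that this retraction is locally constant off $[e,e']$.

By Lemma 3.1(b), the space $(A,d_*)$ is tree-like with the median of $T$. The axioms pass to its asymptotic cones. We do not require tree-like spaces to be connected.

**Lemma 4.1.** *Let $Y$ be tree-like. Every continuum $Q\subset Y$ is locally connected and contains $[y,y']$ for all $y,y'\in Q$. Every arc from $y$ to $y'$ equals $[y,y']$. In particular, $Y$ contains no simple closed curve.*

*Proof.* Join $y$ to $y'$ by an $\varepsilon$-chain in $Q$. By (T1) and (T2), $[y,y']$ lies within $\kappa\varepsilon$ of $Q$. Hence it lies in $Q$. It is then a retract of $Q$, so it is connected, and (T1) gives local connectedness.

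If $z$ lies on an arc from $y$ to $y'$, then $\mu(y,z,y')\in[y,z]\cap[z,y']$. This set lies in both subarcs determined by $z$, so $\mu(y,z,y')=z$. ∎

Consider the following structure on a metric space $X$.

> $(*)$ A closed set $Z\subset X$ is identified, by a bi-Lipschitz homeomorphism, with $\mathbb R\times Y$, where $Y$ is tree-like. A continuous function $\theta:X\to\mathbb R$ equals the first coordinate on $Z$ and is locally constant on $X\setminus Z$.

For rigid $w$, put $Z_w=\langle w\rangle\times A\le G$.

**Lemma 4.2.** *Let $w$ be rigid, and let $X$ be an asymptotic cone of $G$ with base points $o_i$. Let $Z\subset X$ be the limit of $Z_w$, and let $\theta=\lim_\omega(\theta_w-\theta_w(o_i))/m_i$. If $\theta$ is nonconstant, then $(*)$ holds. Moreover,*
$$d\big((q,y),(q',y)\big)\le d\big(1,(w,1)\big)\,|q-q'|.\tag{2}$$

*Proof.* Let $W\subset X$ be the limit of $A\times A$. Both $W$ and $Z$ are closed.

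By Lemma 3.2(a,c), for each $r$ the function $\theta_w$ changes by at most $2$ along any path of length at most $r$ that is far enough from $A\times A$. Subdividing geodesics shows that $\theta$ is $(2/r)$-Lipschitz, for every $r$, on a fixed small ball about any point outside $W$. So $\theta$ is locally constant off $W$.

Now let $p=\lim_\omega(\alpha_i,\beta_i)\in W\setminus Z$. The $d_*$-distance from $\alpha_i$ to the axis of $w$ is at least a fixed positive multiple of $m_i$, for $\omega$-almost all $i$. If $\lim_\omega(\alpha_i',\beta_i')$ is close enough to $p$, then Lemma 3.1 shows that $[\alpha_i,\alpha_i']$ misses the axis. By Lemma 3.2(b), $\theta$ is therefore constant on $B\cap W$ for a small ball $B$ about $p$. Along a geodesic from any point of $B$ to $p$, the function $\theta$ is constant up to the first point of $W$. So $\theta$ is constant on $B$.

Thus $\theta$ is locally constant off $Z$. Since $X$ is connected and $\theta$ is nonconstant, $Z$ is nonempty. Lemmas 3.1(a) and 3.2(b) identify $Z$ with $\mathbb R\times Y$, with first coordinate $\theta$, where $Y$ is a cone of $(A,d_*)$. Inequality (2) holds because $(w,1)$ is central in $Z_w$. ∎

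### Branching planes

A *branching plane* in $X$ is a bi-Lipschitz embedding $g:\mathbb R^2\to X$ with the following property. For each horizontal or vertical line $\sigma$, there is a topologically embedded closed half-plane $\Pi\subset X$ with
$$\Pi\cap g(\mathbb R^2)=\partial\Pi=g(\sigma).$$

**Proposition 4.3.** *Assume $(*)$. Let $g$ be a branching plane such that $\theta g$ is nonconstant on $\mathbb R\times\{0\}$. Then $\theta g(s,t)=u(s)$ is independent of $t$. There is a closed interval $E$, possibly unbounded, such that $u$ is strictly monotone on $E$ and locally constant off $E$. For some map $y:\mathbb R\to Y$,*
$$g(s,t)=(u(s),y(t))\in Z\qquad(s\in E,\ t\in\mathbb R).$$

*Proof.* Identify $\mathbb R^2$ with $P=g(\mathbb R^2)$. Let $\eta:Z\to Y$ be the second coordinate. A *rectangle* will mean a set $I\times J\subset Z$, where $I$ is a nondegenerate compact interval and $J$ is an arc.

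Call a real number *regular* if it is not the value of $\theta|_P$ at a weak local extremum. All but countably many numbers are regular. A regular level set of $\theta|_P$ lies in $Z$, and $\eta$ embeds it in $Y$.

**Step 1.** *If $p\in P$ is not a weak local maximum of $\theta|_P$, then $p=(q,y)\in Z$, and $P$ contains a rectangle $[q,q']\times J$ with $y$ an interior point of the arc $J$. The symmetric statement holds if $p$ is not a weak local minimum.*

We have $p\in Z$ because $\theta$ is not locally constant at $p$. Let $B\subset P$ be a closed Euclidean disc centered at $p$. Choose interior points $p_j\to p$ and regular values $q_j$ with $q<q_j<\theta(p_j)$.

By (Q5), some component $Q_j$ of $B\cap\theta^{-1}(q_j)$ separates $p$ from $p_j$ in $B$. By Lemma 4.1, it is locally connected and contains no simple closed curve. The set $Q_j\cup\partial B$ separates $p$ from $p_j$ in the sphere, and its components are locally connected. By (Q5), it contains a simple closed curve separating these points. This curve crosses the straight segment $pp_j$ and is not contained in $Q_j$. So $Q_j$ contains an arc that meets $pp_j$ and has both endpoints on $\partial B$.

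Write this arc as $\{q_j\}\times J_j$, where $J_j=[e_j,e_j']$. Then $d(y,J_j)\to0$. After passing to a subsequence, the endpoints converge to points $(q,e),(q,e')\in\partial B$. In particular $e,e'\ne y$. By (T2),
$$J_j\subset[e_j,e_l]\cup J_l\cup[e_l',e_j'].$$
For large $j$ and $l$, the two outer sets miss a fixed ball about $y$, by (T1). Thus the arcs $J_j$ eventually coincide in this ball. They therefore contain a common arc $J$ with $y$ in its interior. So $B$ contains $\{q_j\}\times J$ for large $j$, and by compactness it contains $\{q\}\times J$.

We now fill in the region between these arcs. Parametrize $J$ by $[-2,2]$, with $y$ at $0$, and let $\pi:Y\to J=[-2,2]$ be the median retraction. Extend $\pi\eta$ to a continuous function $\nu:X\to\mathbb R$.

Join corresponding endpoints of $\{q\}\times J$ and $\{q_j\}\times J$ by straight segments in $B$. For large $j$, we have $\nu>1$ on one segment and $\nu<-1$ on the other. The image of the resulting loop under $(\theta,\nu)$ winds once around each point of $(q,q_j)\times(-1,1)$. Hence $(\theta,\nu)(B)$ contains this open set.

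The function $\theta$ takes only countably many values on $B\setminus Z$. Likewise, $\pi$ takes only countably many values on the separable set $\eta(B\cap Z)\setminus J$, where it is locally constant. A point of $(q,q_j)\times(-1,1)$ whose coordinates avoid these values can only be the image of the corresponding point of $\mathbb R\times J$. So $B$ contains a dense subset of the rectangle $[q,q_j]\times[-1,1]\subset Z$, and hence all of it.

**Step 2.** *If $R=I\times J\subset P$ is a rectangle, then the inclusion $R\to\mathbb R^2$ is a product map, possibly after exchanging the coordinates of $\mathbb R^2$.*

By invariance of domain, the interior $R^\circ$ of the rectangle is open in $P$. Let $p\in R^\circ$, and let $\sigma$ be a horizontal or vertical line through $p$. In the half-plane $\Pi$ attached along $\sigma$, choose a closed half-disc $\Delta$ centered at $p$ whose diameter $\sigma_0$ lies in $R^\circ$. Let $\Delta^+$ be its semicircle. Let $\sigma_1\subset\sigma_0$ be a closed segment about $p$ disjoint from $\Delta^+$.

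We claim that *there is a finite set $J_0\subset J$ such that $\theta$ is constant on every subinterval of $\sigma_1$ on which $\eta$ avoids $J_0$.*

Suppose that $p',p''\in\sigma_1$ have different $\theta$-values. Choose $q$ strictly between these values. Avoid the countably many values that $\theta$ takes on $\Delta\setminus Z$ or on intervals of $\sigma_0$ where it is constant. Some component $Q$ of $\Delta\cap\theta^{-1}(q)$ separates $p'$ from $p''$ in $\Delta$. It lies in $Z$, and it contains a point $z$ of $\sigma_1$ between $p'$ and $p''$.

We have $\eta(Q)\cap J=\{\eta z\}$. Otherwise, by Lemma 4.1, $\eta(Q)$ contains a subarc $J'$ of $J$. Then $\{q\}\times J'\subset\Delta\cap P=\sigma_0$, contrary to the choice of $q$. In particular, $Q\cap\sigma_0=\{z\}$. But $Q$ must also meet the other arc of $\partial\Delta$ between $p'$ and $p''$. So it contains a point $z^+\in\Delta^+$.

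Let $\pi:Y\to J$ be the median retraction. Since $[\eta z,\eta z^+]\subset\eta(Q)$, axiom (T3) gives $\pi(\eta z^+)=\eta z$. Also $d(\eta z,\eta z^+)\ge\varepsilon$ for some $\varepsilon>0$ independent of $p',p'',q$, because $\sigma_1$ and $\Delta^+$ are disjoint compact sets.

If two such constructions give $\eta z_1\ne\eta z_2$, then (T3) puts $\eta z_1$ in $[\eta z_1^+,\eta z_2^+]$. By (T1),
$$d(\eta z_1^+,\eta z_2^+)\ge\varepsilon/\kappa.$$
Since $\eta(\Delta\cap Z)$ is compact, only finitely many points $\eta z$ can occur. They form the set $J_0$, and the claim follows.

Shrink $\sigma_1$ so that $\eta(\sigma_1)\cap J_0\subset\{\eta p\}$, and consider either half of $\sigma_1$ issuing from $p$. On the closure of a component of $\{\eta\ne\eta p\}$ in this half, $\theta$ is constant, so $\eta$ is injective. Such a component cannot have $\eta=\eta p$ at both ends, so there is at most one. Consequently, either $\theta$ or $\eta$ is constant on an initial segment of this half.

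Thus each of the four coordinate rays of $\mathbb R^2$ at $p$ begins along one of the four coordinate rays of $R$. This is a bijection of germs. It preserves opposite pairs, since two rays are opposite exactly when their union locally separates the other two.

It follows that, in a small Euclidean square in $R^\circ$, each horizontal or vertical segment has either $\theta$ or $\eta$ constant. Crossing segments have different types, so all horizontal segments have the same type. The inclusion is therefore locally a product, up to exchanging coordinates. By connectedness of $R^\circ$ and continuity, it is globally so.

**Step 3.** *The function $\theta g(s,t)$ is independent of $t$.*

Let $q$ be regular, and let $p\in P$ satisfy $\theta(p)=q$. Steps 1 and 2 give two axis-parallel Euclidean rectangles. Each has $p$ in the interior of a side on which $\theta=q$. Off these sides, $\theta>q$ on one rectangle and $\theta<q$ on the other. So they lie on opposite sides of one line and together cover a neighborhood of $p$.

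Hence each regular level set is locally an axis-parallel line. Being closed, it is a disjoint union of complete horizontal or vertical lines. Since $\theta g$ is nonconstant on $\mathbb R\times\{0\}$, some regular level contains a vertical line. By disjointness, all regular levels consist of vertical lines. If $\theta g$ were nonconstant on a vertical line, it would take a regular value there, which is now impossible.

**Step 4.** Write $\theta g(s,t)=u(s)$, and let $E$ be the closed set on which $u$ is not locally constant. Then $g(E\times\mathbb R)\subset Z$.

Suppose that distinct $s,s'\in E$ satisfy $u(s)=u(s')$. The curves $\gamma(t)=\eta g(s,t)$ and $\gamma'(t)=\eta g(s',t)$ are bi-Lipschitz lines in $Y$, with $d(\gamma(t),\gamma'(t))$ bounded. By Lemma 4.1 and (T2), for all $t>0$,
$$\gamma(0)\in[\gamma(-t),\gamma'(-t)]\cup\gamma'([-t,t])\cup[\gamma'(t),\gamma(t)].$$
For large $t$, the outer sets miss $\gamma(0)$. So $g(s,0)\in g(\{s'\}\times\mathbb R)$, contradicting injectivity.

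Thus $u$ is injective on $E$. A bounded component of $\mathbb R\setminus E$ would have equal $u$-values at its endpoints. So $E$ is an interval, and $u$ is strictly monotone on it. For $s$ in the interior of $E$, Steps 1 and 2 apply on both sides of $(s,t)$ and show that $\eta g(s,t)$ is locally constant in $s$. The formula for $g$ follows. ∎

## 5. From one factor to the other

Fix $L$ and a rigid element $w$, and put $\rho=(w,1)$. Let $\Lambda$ be a Lipschitz constant for $\theta_w$. Set
$$M=\Lambda L\,d(1,\rho)\ge1,\qquad\delta=\frac1{2M^2}.$$
Say that an $L$-embedding $k$ *advances at $x$ at scale $m\in\mathbb N$* if
$$\theta_wk(x\rho^m)-\theta_wk(x)\ge\frac m{2M}\qquad\text{and}\qquad\theta_wk(x)-\theta_wk(x\rho^{-m})\ge\frac m{2M}.$$
For $v\in A\setminus\{1\}$, let $\Sigma(v,m,r)\subset A$ be the $r$-neighborhood, for $d_T$, of $\{v^j:|j|\le m\}$.

**Lemma 5.1.** *For all $v\ne1$ and $r$ there is $m_0$ with the following property. Suppose that an $L$-embedding $k$ advances at $x$ at scale $m\ge m_0$. Let $y=x(1,\beta)$ with $\beta\in\Sigma(v,2m,r)$. Then $k$ advances at $y$ at scale $\lceil\delta m\rceil$, and $d(k(y),Z_w)\le m$.*

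*Proof.* Suppose there are counterexamples $k_i,x_i,\beta_i$ with $m_i\to\infty$. Precomposing with left translations, assume that $x_i=1$. Take cones at scales $m_i$, based at $1$ in the source and at $k_i(1)$ in the target. The limit $k_\omega$ is an $L$-bi-Lipschitz embedding. Put
$$g(s,t)=\lim_\omega k_i\big(w^{\lfloor sm_i\rfloor},v^{\lfloor tm_i\rfloor}\big).$$

We check that $g$ is a branching plane. By Lemma 3.1(a), the source cone contains a bi-Lipschitz copy of $Y_0\times Y_0$, where $Y_0$ is the cone of $(A,d_*)$ based at $1$. By Lemma 3.2(b), the subgroups $\langle w\rangle$ and $\langle v\rangle$ give bi-Lipschitz lines in $Y_0$.

Choose $b\in A$ not commuting with $v$. For $l\geq0$, the geodesic $[v^{j'},v^jb^l]\subset T$ passes uniformly close to $v^j$. So Lemma 3.1(b) gives
$$d_*(v^{j'},v^jb^l)\ge d_*(1,b^l)/\kappa-C.$$
Thus from each point of the line given by $\langle v\rangle$ there issues a bi-Lipschitz ray meeting the line only at that point. The same holds for $w$. Taking products and applying $k_\omega$ gives the required half-planes.

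Since $k_i$ advances, Lemma 4.2 and Proposition 4.3 apply. The resulting function $u$ is $M$-Lipschitz, and it increases by at least $1/(2M)$ on each of $[-1,0]$ and $[0,1]$. Hence $E\supset[-\delta,\delta]$, and $u$ is increasing on $E$. For $s<s'$ in $E$, Lemma 3.2(b) and (2) give
$$\frac{s'-s}{\Lambda L}\le d\big(g(s,t),g(s',t)\big)\le d(1,\rho)\,\big(u(s')-u(s)\big).$$
So $u(\delta)-u(0)$ and $u(0)-u(-\delta)$ are both at least $\delta/M$.

There is $t\in[-2,2]$ such that $\lim_\omega k_i(y_i\rho^{\lfloor sm_i\rfloor})=g(s,t)$ for all $s$. Since $g(0,t)\in Z$, both conclusions of the lemma hold for $\omega$-almost all $i$. This is a contradiction. ∎

Iterating the lemma gives an error independent of the scale.

**Lemma 5.2.** *There is $D_0=D_0(L,w)$ such that, after enlarging $m_0$, the conclusion of Lemma 5.1 improves to $d(k(y),Z_w)\le D_0$.*

*Proof.* Let $m_1\ge2$ be a constant for Lemma 5.1 with $v=w$ and $r=0$. Enlarge $m_0$ so that $\delta m_0\ge m_1$. Then $k$ advances at $y$ at a scale at least $m_1$.

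Apply Lemma 5.1 repeatedly at $y$, with $\beta=1$. The scales strictly decrease. The last scale $m'$ that is at least $m_1$ satisfies $\delta m'<m_1$. Hence $d(k(y),Z_w)\le m'<m_1/\delta$. ∎

From now on, fix a rigid $w$ and a conjugate $w'$ not commuting with it. Then $w'$ is rigid, and $Z_w\cap Z_{w'}=1\times A$. Take $D_0$ valid for both elements. By (1), there is $D_1=D_1(L)$ with
$$N_{D_0}(Z_w)\cap N_{D_0}(Z_{w'})\subset N_{D_1}(1\times A).$$
For $\varphi\in\mathrm{Aut}(A)$, say that $k$ is *$\varphi$-aligned at $\beta\in A$* if
$$k\big((1,\beta)\hat\varphi\big)\in N_{D_1}\big((1\times A)\hat\varphi\big).$$
Equivalently, $k^{\hat\varphi}(1,\varphi^{-1}(\beta))\in N_{D_1}(1\times A)$. It is essential that $D_1$ does not depend on $\varphi$.

**Proposition 5.3.** *For all $\varphi\in\mathrm{Aut}(A)$, $v\ne1$, $r$ and $D$, there is $m_0$ with the following property. Let $m\ge m_0$, and suppose that an $L$-embedding $k$ moves each of*
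$$1,\qquad(\varphi(w)^{\pm m},1),\qquad(\varphi(w')^{\pm m},1)$$
*by at most $D$. Then $k$ is $\varphi$-aligned at every point of $\Sigma(v,2m,r)$.*

*Proof.* We have $\hat\varphi\,(w^j,1)=(\varphi(w)^j,1)\,\hat\varphi$, and similarly for $w'$. So $k^{\hat\varphi}$ moves $1$, $(w^{\pm m},1)$ and $(w'^{\pm m},1)$ by amounts bounded in terms of $L$, $D$ and $\varphi$. By Lemma 3.2, for large $m$ it advances at $1$ at scale $m$, for both $w$ and $w'$.

Now $\varphi^{-1}\Sigma(v,2m,r)\subset\Sigma(\varphi^{-1}(v),2m,r')$, with $r'$ independent of $m$. Apply Lemma 5.2 to $k^{\hat\varphi}$, for $w$ and for $w'$. ∎

**Corollary 5.4.** *There is $D_2=D_2(L)$ such that every $L$-embedding that coarsely fixes $A\times1$ and $1\times A$ moves each point of $H$ by at most $D_2$.*

*Proof.* Let $x\in H$. The two factors are normal in $H$, so $k^x$ coarsely fixes them. Proposition 5.3 with $\varphi=1$, together with its mirror version, gives
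$$k^x(1)\in N_{D_1}(1\times A)\cap N_{D_1}(A\times1).$$
Now apply (1). ∎

## 6. Maps that are uniformly quasi-isometric in every basis

Let $\iota\in\mathrm{Aut}(A)$ invert every $a_i$. Call a map $A\to A$ *affine* if it has the form $\beta\mapsto\gamma\beta$ or $\beta\mapsto\gamma\,\iota(\beta)$, with $\gamma\in A$. The affine maps form a group of isometries of $T$.

**Proposition 6.1.** *Let $h:\partial A\to\partial A$. Suppose there is $K$ such that, for every $\varphi\in\mathrm{Aut}(A)$, the map $\varphi^{-1}h\varphi$ is the boundary map of a $K$-embedding $T\to T$. Then $h$ is the boundary map of an affine map.*

*Proof.* For $p\in A\setminus\{1\}$, a *$p$-line* is a translate of the axis of $p$ in $T$. The map $h$ acts injectively on lines through their endpoints.

**Step 1.** *For every primitive $p$, the map $h$ takes $p$-lines to $p$-lines.*

The hypothesis is invariant under conjugation by $\mathrm{Aut}(A)$, so it suffices to treat $p=a=a_1$. Put $b=a_2$. Let $\tau$ send $b$ to $ba$ and fix the other generators.

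Given an $a$-line $\ell$, color an end outside $\partial\ell$ *red* if the ray from $\ell$ to it begins with the letter $b^{-1}$, and *blue* otherwise. Call $\Omega\subset\partial A$ *unsplit* if $\Omega\setminus\partial\ell$ is monochromatic for every $a$-line $\ell$.

A set $\Omega$ without isolated points is unsplit if and only if
$$\sup_{j\ge0}\ d_T\big(\mu(\tau^j\mathbf t),\mu(\tau^j\mathbf t')\big)<\infty\tag{3}$$
for every two triples $\mathbf t,\mathbf t'$ of distinct points of $\Omega$. To see this, note that the effect of $\tau^j$ on $T$ is to slide the terminal vertex of every $b$-edge $j$ steps backwards along its $a$-line. If $\Omega$ is unsplit, then all edges of its convex hull that leave a given $a$-line slide together. So the hull keeps its metric, and (3) holds. If $\Omega$ has both colors at some $a$-line, take $\mathbf t$ very close to a red end and $\mathbf t'$ very close to a blue end. The distance in (3) is then at least $j-C$.

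By hypothesis, the maps $\tau^jh\tau^{-j}$ distort distances between medians uniformly. So (3) holds for $\Omega$ if and only if it holds for $h\Omega$.

The set $\Omega_1=\partial\langle a,bab^{-1}\rangle$ is fixed pointwise by $\tau$, so it is unsplit. Its translate $\Omega_2=\partial\langle a,b^{-1}ab\rangle$ is also unsplit. Their union has both colors at the axis of $a$.

It follows that $h\Omega_1$ and $h\Omega_2$ are unsplit, while their union is not. They therefore have opposite colors at some $a$-line $\ell'$, and so $h\Omega_1\cap h\Omega_2\subset\partial\ell'$. Both $\Omega_i$ contain $a^{\pm\infty}$. Hence $h$ takes the axis of $a$ to $\ell'$. Translating the $\Omega_i$ handles the other $a$-lines.

**Step 2.** *Construction of the affine map.*

Write $\ell'$ for the image of an $a$-line $\ell$. Let $\varepsilon(\ell)=\pm1$ record whether $h$ preserves its orientation.

Let $b$ now be any generator other than $a$, and let $p=a^Nb$, with $N$ large in terms of $K$. A $p$-line runs through a sequence of $a$-lines $\ell_i$. It shares a segment of length $N$ with each, and consecutive ones are joined by a $b$-edge.

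By Step 1, its image is a $p$-line. Since $N$ is large, the image shares a nondegenerate segment with each $\ell_i'$, and runs along it in the direction $\varepsilon(\ell_i)$. The distinct lines $\ell_i'$ and $\ell_{i+1}'$ are at distance at most $C(K)<N$, so they are consecutive along the image. All letters read along the image have the same sign. Hence $\varepsilon(\ell_i)=\varepsilon(\ell_{i+1})$, and $\ell_i'$ is joined to $\ell_{i+1}'$ by an edge labeled $b^{\varepsilon(\ell_i)}$.

Every edge outside the $a$-lines lies on such a $p$-line. Thus $\varepsilon$ is constant. Moreover, each such edge has a well-defined image edge, namely the one joining the images of the two $a$-lines that it meets.

Fix $\ell$. Number the vertices of $\ell$ in the direction of $a$, and those of $\ell'$ in the direction of $a^\varepsilon$. Let $\mathrm{in}_b(i)$ and $\mathrm{out}_b(i)$ be the positions on $\ell'$ of the images of the $b$-edges entering and leaving vertex $i$ of $\ell$. For any generators $b,b'\ne a$, all $i$, and all large $N$,
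$$\mathrm{out}_{b'}(i+N)-\mathrm{in}_b(i)=N.$$
For $b=b'$, this follows from the discussion above. For $b\ne b'$, apply the same reasoning to the primitive element $a^Nba^Nb'$.

These equations force all the functions $\mathrm{in}_b$ and $\mathrm{out}_b$ to be the same translation of $\mathbb Z$. This translation defines an isometry $\ell\to\ell'$ compatible with the images of all attached edges. Together these maps give a graph map $T\to T$ that raises every edge label to the power $\varepsilon$. Such a map is affine. It agrees with $h$ on the endpoints of $a$-lines, which are dense in $\partial A$. ∎

We need a local version of this result.

**Lemma 6.2.** *There is $D_3=D_3(L)$ such that, for every $r_0$, there are a finite set $\Phi\subset\mathrm{Aut}(A)$ containing $1$ and a number $r$ with the following property. Suppose that an $L$-embedding $k$ is $\varphi$-aligned on the ball $B_T(\beta_0,r)$ for all $\varphi\in\Phi$. Then some affine map $\chi$ satisfies*
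$$d\big(k(1,\beta),(1,\chi(\beta))\big)\le D_3\qquad\text{for all }\beta\in B_T(\beta_0,r_0).$$

*Proof.* First suppose that $k$ is $\varphi$-aligned everywhere, for all $\varphi$. Choose maps $h_\varphi:A\to A$ with
$$d\big(k^{\hat\varphi}(1,\beta),(1,h_\varphi(\beta))\big)\le D_1.$$
The inclusion of $(A,d_T)$ in $G$ is Lipschitz and uniformly proper. So each $h_\varphi$ is Lipschitz and uniformly proper for $d_T$, with control depending only on $L$. It is therefore a $K(L)$-embedding.

By construction, $h_\varphi$ is at finite distance from $\varphi^{-1}h_1\varphi$. By Proposition 6.1, $h_1$ has the same boundary map as an affine map $\chi$. So it is uniformly close to $\chi$. This gives the required inequality on all of $A$, with $D_3$ depending only on $L$.

Now suppose the lemma fails for this $D_3$ and some $r_0$. Take counterexamples $k_i$, with sets $\Phi_i$ exhausting $\mathrm{Aut}(A)$ and radii tending to infinity. Precompose and postcompose with left translations from $1\times A$ to arrange that $\beta_0=1$ and $d(k_i(1),1)\le D_1$.

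Balls in $G$ are finite, so a subsequence converges pointwise to an $L$-embedding $k$. This limit is $\varphi$-aligned everywhere, for all $\varphi$, so the first case applies to it. But $k_i=k$ on $1\times B_T(1,r_0)$ for large $i$ in the subsequence. This is a contradiction. ∎

## 7. Unique continuation along $H$

**Theorem 7.1.** *For all $L$ and $D$ there is $R$ such that every $L$-embedding that moves each point of $B_G(1,R)$ by at most $D$ coarsely fixes $H$.*

*Proof.* We may assume that $D\ge D_3$.

Choose $r_0$ so that two affine maps $\chi,\chi'$ are equal whenever $d((1,\chi\beta),(1,\chi'\beta))\le2D$ for all $\beta$ in some ball of radius $r_0-1$ in $T$. To see that this is possible, conjugate $\chi^{-1}\chi'$ so that the ball is centered at $1$. Only finitely many affine maps move $1$ by at most a given amount, and each nontrivial one has unbounded displacement.

Take $\Phi$ and $r$ from Lemma 6.2, and put
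$$V=\{\varphi(w),\varphi(w'):\varphi\in\Phi\},\qquad l=\max_{v\in V}d_T(1,v).$$
Choose $m_0$ so that Proposition 5.3 applies for all $\varphi\in\Phi$ and $v\in V$, with radius $r+l$ and error $D$. Consider the statement

> $(\mathrm S_m)$ The map $k$ moves $(v^j,1)$ and $(1,v^j)$ by at most $D$, for all $v\in V$ and $|j|\le m$.

Choose $R$ so that $B_G(1,R)$ contains the points appearing in $(\mathrm S_{m_0})$, as well as the copies of $B_T(1,r_0)$ in both factors. Let $k$ be as in the theorem. Then $(\mathrm S_{m_0})$ holds.

Suppose that $(\mathrm S_m)$ holds for some $m\ge m_0$, and let $v\in V$. By Proposition 5.3, $k$ is $\varphi$-aligned on $\Sigma(v,2m,r+l)$ for every $\varphi\in\Phi$. So Lemma 6.2 assigns an affine map $\chi_\beta$ to each $\beta\in\Sigma(v,2m,l)$.

By the choice of $r_0$, adjacent vertices receive the same affine map, and $\chi_1$ is the identity. The set $\Sigma(v,2m,l)$ spans a connected subtree, so every $\chi_\beta$ is the identity. Hence $k$ moves $(1,v^j)$ by at most $D_3\le D$ for $|j|\le2m$. The mirror argument treats $(v^j,1)$. This proves $(\mathrm S_{2m})$.

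Therefore $(\mathrm S_m)$ holds for all $m$. Proposition 5.3 now applies with arbitrarily large radius, so $k$ is $\varphi$-aligned on all of $A$ for every $\varphi\in\Phi$. The same argument with the maps $\chi_\beta$ shows that $k$ coarsely fixes $1\times A$. By symmetry, it coarsely fixes $A\times1$. Corollary 5.4 completes the proof. ∎

## 8. Proofs of Theorem A and Corollary B

Say that a subgroup $S$ with $H\le S\le G$ has *unique continuation* if, for all $L$ and $D$, there is $R$ such that every $(L,L)$-quasi-isometry of $G$ moving each point of $B_G(1,R)$ by at most $D$ coarsely fixes $S$. By Theorem 7.1, $H$ has unique continuation.

**Lemma 8.1.** *Suppose that $S$ has unique continuation, and let $f$ be any quasi-isometry of $G$. Then there are a finite-index subgroup $S_0\le S$ and an injective homomorphism $\Theta:S_0\to G$ at bounded distance from $f|_{S_0}$.*

*Proof.* The set
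$$\mathcal C=\Big\{(u,g)\in S\times G:\ \sup_{z\in S}d\big(f(uz),gf(z)\big)<\infty\Big\}$$
is a subgroup of $S\times G$.

For $x\in S$, put $f_x(z)=f(x)^{-1}f(xz)$. These maps fix $1$, and they and their quasi-inverses $\bar f_x$ have uniform constants. So they have only finitely many restrictions to any given ball.

For a suitable fixed $R$, if $f_x=f_y$ on $B_G(1,R)$, then unique continuation shows that $\bar f_yf_x$ coarsely fixes $S$. Then $f_x$ and $f_y$ are at bounded distance on $S$, which says that
$$\big(yx^{-1},\,f(y)f(x)^{-1}\big)\in\mathcal C.$$
Hence the first projection of $\mathcal C$ has finite index in $S$.

For $(u,g)\in\mathcal C$, the quasi-isometry $z\mapsto u^{-1}\bar f(gf(z))$ has uniform constants and coarsely fixes $H$. By Corollary 5.4, it moves $1$ by a uniformly bounded amount. Thus $d(f(u),g)$ is bounded on $\mathcal C$. In particular, both projections of $\mathcal C$ have finite kernel.

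Let $G_0\le G$ be torsion-free of finite index, as in (Q4). Then $\mathcal C\cap(G_0\times G_0)$ is the graph of the required homomorphism. ∎

**Lemma 8.2.** *If $B\le A$ is nonabelian, then the normalizer of $B\times1$ in $G$ lies in $H$. For $N\ge1$, the centralizer of $\langle a_1^N,\dots,a_{n-1}^N\rangle\times1$ in $G$ is $1\times A$.*

*Proof.* The group $B\times1$ fixes every conjugacy class that meets $A$. Any other class is represented, after inversion if necessary, by a reduced cyclic word containing $c$. Let $s\in A$ be the possibly trivial syllable preceding this $c$.

Applying $(\alpha,1)$ cancels no letters $c^{\pm1}$. If $s$ is preceded by $c$, it becomes $s\alpha^{-1}$. If it is preceded by $c^{-1}$, then $s\ne1$, and it becomes $\alpha s\alpha^{-1}$. In both cases it takes infinitely many values as $\alpha$ ranges over $B$. So the classes with finite $(B\times1)$-orbit are exactly those meeting $A$.

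An element of the normalizer therefore sends $w$ into a conjugate of $A$. Since $A$ is the smallest free factor containing $w$, this element preserves $[A]$. It cannot exchange the two factors, so it lies in $H$.

Finally, $(\varphi_1,\varphi_2)\in H$ commutes with all $(a_j^N,1)$ exactly when $\varphi_1$ fixes all $a_j^N$. Roots in $A$ are unique, so this means that $\varphi_1=1$. ∎

Each basis of $F$ has $n$ *coordinate factors*, each generated by all but one of the basis elements. For the standard basis, let $H_i$ be the stabilizer of the conjugacy class of the coordinate factor omitting $a_i$.

**Proposition 8.3.** *A quasi-isometry $k$ of $G$ that coarsely fixes $H_1,\dots,H_{n-1}$ also coarsely fixes $H$.*

*Proof.* By Theorem 7.1 and Lemma 8.1, $k$ is close on a finite-index subgroup $H_0\le H$ to an injective homomorphism $\Theta:H_0\to G$. We show that $\Theta$ is the inclusion.

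Since $n\ge3$, each of $(a_j,1)$ and $(1,a_j)$ lies in some $H_i$: take $i\ne j$. Let $u\in H_0$ be a nontrivial power of one of these elements. The elements $u^{-t}\Theta(u)^t$, for $t\in\mathbb Z$, lie in a finite set. Two of them coincide, so $\Theta$ fixes a nontrivial power of $u$.

We can therefore choose a characteristic finite-index subgroup $A_0\le A$ with $A_0\times A_0\le H_0$, and $N\geq1$ such that $a_j^N\in A_0$ and $\Theta$ fixes $(a_j^N,1)$ and $(1,a_j^N)$ for all $j$. By the centralizer statement of Lemma 8.2 and its mirror version,
$$\Theta(\alpha,1)=(h(\alpha),1),\qquad\Theta(1,\alpha)=(1,h'(\alpha))$$
for injective homomorphisms $h,h':A_0\to A$. The group $\Theta(H_0)$ normalizes $h(A_0)\times1$, so it lies in $H$.

In particular, $k(A\times1)$ lies in a bounded neighborhood of $A\times1$. The same argument applies to a quasi-inverse of $k$. So $h(A_0)$ has finite index in $A$, and $h$ induces a homeomorphism $\partial h$ of $\partial A$.

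If $\Theta(\varphi_1,\varphi_2)=(\varphi_1',\varphi_2')$, then
$$h\varphi_1=\varphi_1'h\quad\text{and}\quad h'\varphi_2=\varphi_2'h'\qquad\text{on }A_0.\tag{4}$$
For $\alpha\in A$, let $e_\alpha=(\partial h)^{-1}\circ\alpha\circ\partial h$. These are boundary maps of quasi-isometries of $T$ with constants independent of $\alpha$. By (4), the family $\{e_\alpha\}$ is invariant under conjugation by the first projection of $H_0$, which has finite index in $\mathrm{Aut}(A)$. So every $e_\alpha$ satisfies the hypothesis of Proposition 6.1, and is induced by an affine map.

Since $h(a_j^N)=a_j^N$, the $N$th power of $e_{a_j}$ is left multiplication by $a_j^N$. Thus the affine map $e_{a_j}$ translates the axis of $a_j$ forward by one edge, and so it is left multiplication by $a_j$.

It follows that $\partial h$ commutes with $A$. Since $\partial h\circ\alpha=h(\alpha)\circ\partial h$ for $\alpha\in A_0$, the homomorphism $h$ is the inclusion. The same holds for $h'$. Now (4) and uniqueness of roots give $\varphi_i'=\varphi_i$. ∎

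**Theorem 8.4.** *The group $G$ has unique continuation.*

*Proof.* Let $k$ be an $(L,L)$-quasi-isometry moving each point of $B_G(1,R)$ by at most $D$. Call a basis of $F$ *good* if $k$ coarsely fixes the stabilizers of the conjugacy classes of all its coordinate factors.

If $R$ is large in terms of $L$ and $D$, the standard basis is good. To see this, apply Theorem 7.1 to $k^g$ for the finitely many permutations $g$ of that basis.

Permuting or inverting basis elements preserves goodness. The Nielsen move $x_1\mapsto x_1x_2$ changes only one coordinate factor, the one omitting $x_2$. By Proposition 8.3, applied to $k^g$ for a suitable change of basis $g$, this move also preserves goodness. Hence every basis is good.

So $k^g$ coarsely fixes $H$ for every $g\in G$. By Corollary 5.4,
$$d(k(g),g)=d(k^g(1),1)\le D_2(L).\qquad∎$$

**Proof of Theorem A.** Let $f$ be an $(L,L)$-quasi-isometry. By Theorem 8.4 and Lemma 8.1, it is close on a finite-index subgroup to an injective homomorphism $\Theta$. The image of $\Theta$ is coarsely dense, so it has finite index. By (Q3), $\Theta$ is conjugation by some $g\in G$. Thus $f$ is at finite distance from $x\mapsto gx$.

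The $L$-embedding $k=g^{-1}f$ therefore coarsely fixes $G$. Applying Corollary 5.4 to each $k^x$ gives $d(f(x),gx)\le D_2(L)$ for all $x$.

Finally, if left multiplication by $g$ has bounded displacement, then $g$ has finitely many conjugates. It then centralizes a finite-index subgroup, so $g=1$ by (Q3). This gives uniqueness and injectivity. ∎

**Proof of Corollary B.** Let $q:\Gamma\to G$ be a quasi-isometry, with quasi-inverse $\bar q$. For $\gamma\in\Gamma$, the maps $x\mapsto q(\gamma\,\bar q(x))$ are quasi-isometries of $G$ with uniform constants. By Theorem A, each is uniformly close to left multiplication by a unique element $g_\gamma$.

Uniqueness makes $\gamma\mapsto g_\gamma$ a homomorphism. The uniform bound places it at bounded distance from $q$. A homomorphism that is a quasi-isometry has finite kernel and finite-index image. ∎

## 9. Outer space

Let $\mathcal X$ be the Outer space of volume-one marked metric graphs of rank $n$. Put
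$$d_{\rm Lip}(x,y)=\log\sup_{\gamma\ne1}\frac{\ell_y(\gamma)}{\ell_x(\gamma)},\qquad d_s(x,y)=d_{\rm Lip}(x,y)+d_{\rm Lip}(y,x).$$
A *quasi-isometry* of $\mathcal X$ is a map that satisfies the usual two inequalities for $d_{\rm Lip}$ on ordered pairs and has $d_s$-coarsely dense image. It has a quasi-inverse of the same kind.

We use two known facts.

- The supremum above is the least Lipschitz constant of a change of marking. It is attained on a *candidate* of $x$: an embedded circle, figure eight or barbell [FM1].
- Incoming balls $\{x:d_{\rm Lip}(x,y)\le r\}$ are compact [AK, §3.1].

**Proof of Theorem C.** Let $f$ be a quasi-isometry of $\mathcal X$, with quasi-inverse $\bar f$. Let $\mathcal R$ be the $G$-orbit of roses with equal edge lengths. Below, "bounded" means bounded in terms of $f$ and $n$ only.

*Normalization on $\mathcal R$.* A maximal tree in $x\in\mathcal X$ gives a basis of based loops of length at most $2$. So some $y\in\mathcal R$ has $d_{\rm Lip}(y,x)\le\log2n$.

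Given $y\in\mathcal R$, choose $y'\in\mathcal R$ with $d_{\rm Lip}(y',f(y))\le\log 2n$. Then $d_{\rm Lip}(\bar f(y'),y)$ is bounded. By compactness of incoming balls and transitivity on $\mathcal R$, so is $d_s(\bar f(y'),y)$. Hence $d_s(y',f(y))$ is bounded. The same argument applies to $\bar f$.

The orbit map $G\to(\mathcal R,d_s)$ is a coarse equivalence. Thus $f$ induces a coarse equivalence of $G$, which is a quasi-isometry because $G$ is finitely generated. By Theorem A, after composing with an element of $G$, we may assume that $f$ and $\bar f$ move $\mathcal R$ a bounded $d_s$-distance.

*Arbitrary points.* Let $x\in\mathcal X$, and let $\gamma$ be a candidate of $x$, of length $\varepsilon\le2$. It crosses some nonseparating edge exactly once. Take a base vertex on $\gamma$ and a maximal tree avoiding that edge. This gives a basis $(\gamma,b,\dots)$ of based loops of length at most $2$.

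Put $N=\lceil1/\varepsilon\rceil$. The basis $(\gamma,b\gamma^N,\dots)$ consists of based loops of length at most $5$. So the roses of both bases have bounded $d_{\rm Lip}$-distance to $x$, and hence to $f(x)$.

Work in the universal cover of $f(x)$, with length function $\ell$. The lengths $\ell(\gamma)$ and $\ell(b\gamma^N)$ are bounded. Some point is moved a bounded distance by both $\gamma$ and $b$, so the same is true of its projection $o$ to the axis of $\gamma$.

The axes of $\gamma$ and $b\gamma b^{-1}$ overlap in length at most $2\ell(\gamma)$, since otherwise their nontrivial commutator would fix a point. For $g=b\gamma^N$, it follows that
$$d(g^{-1}o,go)\ge2N\ell(\gamma)-C,\qquad d(o,go)\le N\ell(\gamma)+C,$$
with $C$ bounded. In a tree, $\ell(g)\ge d(g^{-1}o,go)-d(o,go)$. So $N\ell(\gamma)$ is bounded, and hence so is $\ell_{f(x)}(\gamma)/\ell_x(\gamma)$.

This holds for every candidate, so $d_{\rm Lip}(x,f(x))$ is bounded. Applying the same conclusion to $\bar f$ at $f(x)$ bounds $d_{\rm Lip}(f(x),x)$. ∎
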